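\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\eps{\varepsilon}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cE{\mathcal{E}}
\def\fB{\mathfrak{B}}
\def\fm{\mathfrak{m}}
\def\fv{\mathfrak{v}}
\def\sP{\mathsf{P}}
\def\sQ{\mathsf{Q}}
\def\wT{\widetilde{T}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Critical Statistics of Eigenvalues in a Hierarchical Model]
{Critical Statistics of Eigenvalues at the Anderson Transition in a Hierarchical Model}
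\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On a hierarchical lattice with branching number $p$, consider the sum of a random
potential and of independent GUE matrices, one for each ball. When the entries
attached to a ball of volume $N$ have variance $g/N^{2}$, this is the ultrametric
ensemble at the critical point of its Anderson transition. We prove that for every
$p\geq2$, every $g>0$ and every energy $E$ where the density of states $\rho$ is
positive, the local eigenvalue process converges in law. The limit depends on $g$,
$E$ and the potential only through the number $\tau=g\rho(E)^{2}$. Different values
of $\tau$ give different limits, and none of them is the Poisson process or the
sine process. This establishes, for this model, the predicted universal critical
statistics and their one-parameter scaling. The proof uses no small parameter. It
rests on an exact area theorem: an averaged characteristic polynomial times an
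averaged inverse characteristic polynomial is the derivative of a univalent
function.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

Hierarchical lattices go back to Dyson \cite{Dyson69}, who used them to follow a
phase transition one scale at a time. The same idea has often been tried on the
Anderson transition. For the hierarchical Laplacian plus a random potential, however,
one finds pure point spectrum and Poisson statistics of eigenvalues
\cite{Molchanov,Kritchevski,vSW17}. Randomizing the coefficients of the Laplacian
leads to Poisson statistics again \cite{BGMS}, with explicit rates in total
variation due to Bendikov, Braverman and Pike \cite{BBP}.

A transition does appear when the averaging operator attached to each ball is
replaced by a full random matrix. This gives the \emph{ultrametric ensemble} of
Fyodorov, Ossipov and Rodriguez \cite{FOR}, in which the entries attached to a ball
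of volume $N$ have variance $gN^{-2-\eps}$. Von Soosten and Warzel, working mainly
with the real symmetric version, proved Poisson statistics for $\eps>0$
\cite{vSW18}. They proved random matrix statistics in the bulk for $\eps<-1$ and for
$-1<\eps<-1/2$ \cite{vSW18,vSW19}. The critical point is $\eps=0$.

At the critical point of an Anderson transition physicists expect a third kind of
universal statistics, neither Poisson nor Wigner--Dyson \cite{AZKS,SSSLS}. For
hopping which decays like the inverse volume they expect a whole line of such
statistics, labelled by one dimensionless coupling \cite{Levitov,MFDQS,FOR,EM}. The
evidence is perturbative and numerical; see \cite{BG} for the ultrametric ensemble.
Intermediate statistics have been obtained for one-dimensional operators with
vanishing or decaying disorder \cite{KS,KVV}, for the Rosenzweig--Porter model
\cite{KunzShapiro} and for certain integrable ensembles \cite{BGS}. See also
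\cite{GR} on the crossover for band matrices and \cite{FYY} on power-law band
matrices. To our knowledge, the existence of a limit has not been proved at the
transition of any fixed homogeneous random operator.

We prove it for the critical ultrametric ensemble in its original, complex
Hermitian, form; see Theorem~\ref{thm:main}. At every coupling $g$, and at every
energy $E$ where the density of states $\rho$ is positive, the rescaled eigenvalues
converge to a stationary point process $\Lambda_{\tau}$ which depends only on
$\tau=g\rho(E)^{2}$. The processes $\Lambda_\tau$ are pairwise distinct, are not
Poisson, and have linearly growing smoothed number variance. Our method needs
unitary symmetry, and the real symmetric case remains open.

The difficulty is easy to describe. A large ball consists of $p^{J}$ smaller balls,
and to compare two ensembles we exchange these one at a time. Each exchange must
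cost $o(p^{-J})$. But changing the density of a single small ball already has an
effect of order $p^{-J}$, and for intermediate $g$ there is no expansion which
separates this effect from the others. We use two exact structures instead. First,
given the surroundings of the small ball, the eigenvalue process is determinantal
and its kernel depends linearly on the kernel of the small ball. The mean of the
latter is fixed by the density alone, so the cost of an exchange is \emph{quadratic}
in the change of the kernel. Second, this change is controlled by the derivative of
a univalent function, so its square is an area. Bounded area gives precisely the
borderline order $p^{-J}$, and an exact formula for the loss of area gives a further
factor $e^{-cJ}$.

The determinantal structure goes back to Br\'ezin and Hikami \cite{BH} and
Johansson \cite{Johansson}. For ratios of characteristic polynomials see
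\cite{Guhr,ASW}. The replacement scheme is Lindeberg's. Univalence is familiar in
the limit of large matrices, from free convolution with the semicircle law
\cite{Biane} and its relation to the Loewner equation \cite{Bauer}. We have not
seen the exact finite-dimensional version, Proposition~\ref{prop:area}, elsewhere.

\subsection*{Notation}

We write $\C_+$ for the upper half-plane, $d^2z$ for area, and
$\|X\|_q=(\E|X|^q)^{1/q}$. Positive constants $C,c$ may depend on the ensembles,
energies, observables and exponents under discussion, but never on the level $n$.
A GUE matrix $\Phi$ is normalized by $\E|\Phi_{xy}|^2=1$ for all $x,y$.

Let $\cP$ be the class of nonzero real multiples of the functions
\[
P(z)=e^{-\gamma z}\prod_{i=1}^M(z-\lambda_i),\qquad M\ge0,\quad\gamma,\lambda_i\in\R .
\]
We call $\gamma$ the \emph{exponent} of $P$ and put
$m_P=-P'/P=\gamma+\sum_i(\lambda_i-z)^{-1}$. For $y=\im z>0$,
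\begin{gather}
|m_P'(z)|\le \im m_P(z)/y,\qquad |m_P''(z)|\le 2\im m_P(z)/y^2,\label{eq:ward}\\
|P(\mu)|\le|P(z)|\quad\text{if }\re\mu=\re z\text{ and }|\im\mu|\le y.\label{eq:mono}
\end{gather}
We use the ratios
\[
K_P(z,\mu)=\frac{P(\mu)}{(z-\mu)P(z)},\qquad
\fB_P(y,v)=\frac{P(v-iy/2)}{P(v+iy/2)} .
\]
By \eqref{eq:mono}, $|\fB_P(y,v)|\le1$ for $y>0$ and $v\in\C_+$. With $\xi$ a
standard Gaussian variable, the forward and backward heat operators are
\[
e^{s\partial^2/2}f(z)=\E f(z+\sqrt s\,\xi),\qquad
e^{-s\partial^2/2}f(z)=\E f(z+i\sqrt s\,\xi).
\]

\subsection*{Outline}

Section~\ref{sec:model} defines the ensemble and shows that its density of states
is continuous. The main theorem is stated in Section~\ref{sec:main}, together with
the example of \cite{FOR}. In Section~\ref{sec:comparison} we deduce convergence
and universality from three lemmas. The principal one, on loss of memory, is proved
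in Section~\ref{sec:memory}. Section~\ref{sec:limit} establishes the properties of
the limit. The Appendix contains three facts about the heat flow.

\section{The Ultrametric Ensemble}
\label{sec:model}

Fix an integer $p\ge2$, a coupling $g>0$ and an integer $k_0\ge0$. The matrix $H_n$
acts on a ball of volume $p^n$ in the ultrametric group $\bigoplus_{k\ge1}\Z(p)$.
We start from a \emph{seed}
\[
H_{k_0}=A+\diag(V_x)
\]
of size $p^{k_0}$. The $V_x$ are i.i.d., with an absolutely continuous density $f$
of finite Fisher information $\int f'^2/f$. In particular $f$ is bounded. The matrix
$A$ is an arbitrary random Hermitian matrix independent of the $V_x$, and we assume
that $\|H_{k_0}\|$ has a finite moment of some positive order. For $n>k_0$ set
\begin{equation}
H_n^{(\kappa)}=H_{n-1}^1\oplus\dots\oplus H_{n-1}^p+\frac{\sqrt{\kappa g}}{p^n}\,\Phi,
\qquad H_n=H_n^{(1)}.
\label{eq:model}
\end{equation}
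Here the $H^i_{n-1}$ are independent copies of $H_{n-1}$ and $\Phi$ is an
independent GUE matrix of size $p^n$. The parameter
$\kappa\in[1,p^2/(p^2-1)]$ affects only the top level and is a boundary condition.
The value $\kappa=1$ discards the matrices attached to larger balls. The value
$\kappa=p^2/(p^2-1)$ gives the compression of the infinite-volume operator to the
ball.

\subsection*{Three basic estimates}

Let $X$ be an $M\times M$ matrix which is the sum of a diagonal matrix with
independent entries and an independent Hermitian matrix. Suppose that these entries
have densities bounded by $C/N$ and Fisher informations bounded by $C/N^2$, and put
$\nu=M/N$. The multi-level Wegner estimate \cite{GV,CGK} states that the number
$\#(I)$ of eigenvalues in an interval $I$ satisfies
\begin{equation}
\E\binom{\#(I)}{r}\le\frac{(C\nu|I|)^r}{r!},\qquad r\ge1,
\label{eq:wegner}
\end{equation}
with $C$ independent of $r$. Summing over dyadic intervals around $\re z$ we get,
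for $\im z\ge c/\nu$ and each fixed $q$,
\begin{equation}
\big\|\im\Tr(X-z)^{-1}\big\|_q\le C\nu,\qquad
\big\|\Tr(X-z)^{-1}\big\|_q\le C\nu\log(2M).
\label{eq:moments}
\end{equation}

Adding $x\in\R$ to $X$ translates all diagonal entries. The Fisher information in
$x$ is at most $CM/N^2$, so for every bounded measurable $F$ the Cram\'er--Rao
inequality gives
\begin{equation}
\Big|\frac{d}{dx}\E F(X+x)\Big|\le \frac{C\sqrt M}{N}\,\|F(X+x)\|_2 .
\label{eq:shift}
\end{equation}

For $P\in\cP$ with zeros $\lambda_i$ and exponent $\gamma$, let $D_sP$ be the random
element of $\cP$ with exponent $\gamma$ whose zeros are the eigenvalues of
\[
\diag(\lambda_i)+\sqrt s\,\Phi-s\gamma .
\]
We realize these zeros as a Dyson Brownian motion \cite{Dyson62} with drift
$-\gamma$. By It\^o's formula, $m_t=m_{D_tP}$ satisfies
\begin{equation}
m_s(z)=m_0(z)+\int_0^s m_t(z)m_t'(z)\,dt+\mathcal N_s(z),
\label{eq:ito}
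\end{equation}
where $\mathcal N$ is a martingale and, with $y=\im z$,
\begin{equation}
\frac{d\langle\mathcal N,\overline{\mathcal N}\rangle_t}{dt}
=\sum_i\frac1{|\lambda_i(t)-z|^{4}}
=\frac{\im m_t(z)}{2y^3}-\frac{\re m_t'(z)}{2y^2}.
\label{eq:qv}
\end{equation}
Suppose that $s\le C$, $y\ge1$, and $\|\im m_t(z)\|_{2q}\le C$ for $t\le s$, where
$q\ge2$. Then \eqref{eq:ward} and the Burkholder inequality yield
\begin{equation}
\|m_s(z)-m_0(z)\|_q\le\frac Cy\Big(1+\sup_{t\le s}\|m_t(z)\|_{2q}\Big).
\label{eq:step}
\end{equation}

\subsection*{The density of states}

Write $S_n(z)=p^{-n}\Tr(H_n-z)^{-1}$.

\begin{proposition}
\label{prop:dos}
There is a continuous function $\fm:\R\to\C$ such that, with $N=p^n$,
\begin{equation}
\sup_{E\in\R}\big\|S_n(E+iN^{-3/4})-\fm(E)\big\|_2\le CN^{-1/13}.
\label{eq:locallaw}
\end{equation}
The mean eigenvalue distribution of $H_n^{(\kappa)}$ converges weakly to the
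probability measure with density $\rho=\pi^{-1}\im\fm$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:moments} and \eqref{eq:step} to $NH_n$. For $\eta=\im z\ge1/N$,
\begin{equation}
\Big\|S_n(z)-\frac1p\sum_{i=1}^pS^i_{n-1}(z)\Big\|_2\le\frac{Cn}{N\eta}.
\label{eq:onelevel}
\end{equation}
Take $\eta=\eta_n=N^{-3/4}$ and iterate $j$ times, where $p^j\asymp N^{1/6}$. Up to
an error $Cnp^j/(N\eta_n)$, the variable $S_n(z)$ is an average of $p^j$
independent variables of norm at most $Cn$. Hence
$\|S_n(z)-\E S_n(z)\|_2\le CnN^{-1/12}$.

By \eqref{eq:shift}, the analytic function $\E S_n$ has derivative at most
$Cn\sqrt N$ on $\{\im z\ge1/N\}$. Together with \eqref{eq:onelevel} this gives
\[
|\E S_{n+1}(E+i\eta_{n+1})-\E S_n(E+i\eta_n)|\le CnN^{-1/4}.
\]
Thus $\E S_n(E+i\eta_n)$ has a uniform limit $\fm(E)$, and \eqref{eq:locallaw}
holds. Vague convergence to $\rho(E)\,dE$ follows. Finally, the matrices attached to
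the levels above $k$ have total normalized Hilbert--Schmidt norm $O(p^{-k/2})$ in
mean square. By the Hoffman--Wielandt inequality the mean distributions are tight,
and their limit does not depend on $\kappa$.
\end{proof}

\section{The Critical Convergence}
\label{sec:main}

Fix an energy $E$ with $\rho(E)>0$. The eigenvalues near $E$, measured in units of
their mean spacing, form the point process
\[
M_n=\sum_{\lambda\in\mathsf{Spec}(H_n^{(\kappa)})}\delta_{p^n\rho(E)(\lambda-E)} .
\]
We give locally finite measures the vague topology. Our main result is the
following.

\begin{theorem}
\label{thm:main}
Fix $p\ge2$ and $\kappa\in[1,p^2/(p^2-1)]$. There is a family
$\{\Lambda_\tau\}_{\tau>0}$ of stationary point processes on $\R$, of intensity one,
with the following properties.
\begin{enumerate}[(a)]
\item For every $g>0$, every seed, and every $E$ with $\rho(E)>0$,
\[
M_n\longrightarrow\Lambda_\tau\quad\text{in law as }n\to\infty,
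\qquad\text{where }\tau=g\rho(E)^2 .
\]
\item There are constants $0<c_\tau<C_\tau<\infty$ such that for all $y\ge1$,
\[
c_\tau y\le\Var\int\frac{\Lambda_\tau(dx)}{1+(x/y)^2}\le C_\tau y .
\]
In particular $\Lambda_\tau$ is not the sine process, for which this variance is
bounded.
\item The laws of the $\Lambda_\tau$ are pairwise distinct, and none of them is
Poisson.
\end{enumerate}
\end{theorem}

By \eqref{eq:wegner}, all correlation measures of $M_n$ converge as well. Every
$\tau>0$ occurs in (a). Indeed, for given $g$ take $A=0$, standard Gaussian $V_x$
and $k_0$ large. Then $\rho$ gives mass at least $1/2$ to $[-2,2]$. Being continuous
and integrable, it takes every value in $(0,1/8]$.

As an example consider the critical ensemble of \cite{FOR}. Its entries are
independent centered Gaussian variables, complex off the diagonal, with
\[
\E H_{xx}^2=W^2>0,\qquad \E|H_{xy}|^2=g_0\,p^{-2d(x,y)}\quad(x\ne y),
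\]
where $p^{d(x,y)}$ is the volume of the smallest ball containing $x$ and $y$. Take
$g=g_0(1-p^{-2})$ and $\kappa=p^2/(p^2-1)$, and choose $k_0$ with
$g_0p^{-2k_0-2}<W^2$. The levels above $k_0$ in \eqref{eq:model} produce the right
variance when $d(x,y)>k_0$, and the variance $g_0p^{-2k_0-2}$ otherwise. A Gaussian
seed supplies the difference. Thus the theorem applies for all $g_0,W>0$.

\subsection*{Renormalized variables}

Put $\gamma=-\re\fm(E)/\rho(E)$ and $a=\tau\gamma/(p-1)$. Let $P_n\in\cP$ have
exponent $\gamma$ and zeros $p^n\rho(E)(\lambda-E)+a$, where $\lambda$ runs over the
eigenvalues of $H_n$. With independent copies $P^i_{n-1}$, define
\begin{equation}
P_{n,t}=D_t\Big(\prod_{i=1}^pP_{n-1}^i(\cdot/p)\Big),\qquad
\delta_{n,t}=m_{P_{n,t}}-i\pi,\qquad 0\le t\le\kappa\tau .
\label{eq:rg}
\end{equation}
Since $pa-\tau\gamma=a$ and the GUE is unitarily invariant, $P_{n,\tau}$ has the law
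of $P_n$. Likewise, the zeros of $P_{n,\kappa\tau}$ are distributed as a fixed
translate of $M_n$. Note that $\tau$ is the only parameter in this recursion.

\begin{lemma}
\label{lem:apriori}
Let $N=p^n$.
\begin{enumerate}[(a)]
\item If $0<y\le N^{1/30}$, $v\in\C_+$ and $|v|\le N^{1/30}$, then
$|\E\fB_{P_n}(y,v)-e^{-\pi y}|\le CN^{-1/30}$.
\item For each integer $q\ge1$ we have $\E\delta_{n,t}(z)^q=o(1)$ and
$\|\delta_{n,t}(z)\|_q\le C_q+o(1)$ as $n\to\infty$. Here $C_q$ is independent of
$z$, and the errors are uniform in $t$ and in $z$ in compact subsets of
$\{\im z\ge1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_*=a+i\rho(E)N^{1/4}$. By \eqref{eq:locallaw} and \eqref{eq:step},
$\|\delta_{n,t}(v_*)\|_2\le CN^{-1/13}$. We have
$\log\fB_P(y,v_*)=\int_{v_*-iy/2}^{v_*+iy/2}m_P$, which has nonpositive real part.
Therefore \eqref{eq:ward} gives
\[
\E|\fB_{P_n}(y,v_*)-e^{-\pi y}|\le CyN^{-1/13}+Cy^2N^{-1/4}.
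\]
By \eqref{eq:shift}, the analytic function $v\mapsto\E\fB_{P_n}(y,v)$ has derivative
$O(N^{-1/2})$ on $\C_+$. This proves (a).

Similarly, \eqref{eq:moments} and \eqref{eq:shift} show that $\E\delta_{n,t}(z)^q$
has derivative $O(n^qN^{-1/2})$ for $\im z\ge1$. Its value at $v_*$ is
$O(n^qN^{-1/13})$, so it tends to zero. For even $q$ and $\delta\in\C$, Young's
inequality gives $(\re\delta)^q\le2\re(\delta^q)+C(\im\delta)^q$. The moments of
$\im\delta_{n,t}$ are bounded by \eqref{eq:moments}, and (b) follows.
\end{proof}

\section{Comparison of Two Ensembles}
\label{sec:comparison}

By an \emph{observable} we mean a function
\[
F(P)=\prod_{a=1}^r\frac{P(\mu_a)}{P(z_a)},
\]
where $z_1,\dots,z_r,\mu_1,\dots,\mu_r$ are distinct points of $i\R$ with
$1\le|\mu_a|\le2$ and $3\le|z_a|\le4$. Every ratio $P(\mu_b)/P(z_a)$ has modulus at
most one.

\begin{theorem}
\label{thm:comparison}
Let $P_{n,t}$ and $P'_{n,t}$ arise from two choices of coupling, seed and energy
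with the same $\tau$. For every observable $F$ and $n'\in\{n,n+1\}$,
\[
|\E F(P_{n,\kappa\tau})-\E F(P'_{n',\kappa\tau})|\le Cn^{-2}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Taking the two choices equal, we see that $\E F(P_{n,\kappa\tau})$ converges. Taking
them different, we see that the limit depends only on $\tau$.

The analytic functions on $\C_+$ with $\im m\ge0$ and $|m(i)|\le C$ form a compact
set. So by Lemma~\ref{lem:apriori}(b) the laws of $m_{P_{n,\kappa\tau}}$ are tight.
For $\mu\in i[1,2]$ and $z\in i[3,4]$, the ratio
$P(\mu)/P(z)=\exp\int_\mu^zm_P$ is a bounded continuous function of $m_P$, and its
conjugate is $P(-\mu)/P(-z)$. Thus the observables, and their limits as points
merge, give all joint moments of these ratios. These moments determine the law of
$m$ on $i[1,2]$, hence on $\C_+$. Therefore $m_{P_{n,\kappa\tau}}$ converges in law
to a random function $m$ whose law depends only on $\tau$.

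The measure in the Nevanlinna representation depends continuously on $m$, so the
zeros converge to a point process $\Lambda_\tau$. By \eqref{eq:shift}, a fixed
translation changes the law of the zeros by $O(p^{-n/2})$ in total variation. Hence
$M_n\to\Lambda_\tau$, and both $m$ and $\Lambda_\tau$ are stationary. Finally
$\E\im m(iy)=\pi$ for $y\ge1$ by Lemma~\ref{lem:apriori}(b). So $m$ has no linear
term, $\im m(z)=\int\im(x-z)^{-1}\Lambda_\tau(dx)$, and the intensity is one.
\end{proof}

We now set up the proof of Theorem~\ref{thm:comparison}. Let $\alpha$ be a large
constant, chosen below, and let $n$ be large. For the rest of this section and the
next, put
\[
J=\lceil\alpha\log n\rceil,\qquad N=p^{n-J},\qquad \ell_j=p^{-j},\qquad\ell=\ell_J .
\]
Thus $p^J$ is polynomial in $n$, while $N$ is exponential. Let $s_j=\tau\ell_j^2$ for
$1\le j<J$, and $s_J=\kappa\tau\ell^2$.

Consider a $p$-ary tree of height $J$. Its leaves carry independent elements of
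$\cP$, each distributed as $P_{n-J}$ or as $P'_{n'-J}$. A vertex of height $j$
carries $D_{s_j}$ of the product of the functions at its children. If all leaves are
of the first type, the root carries $P_{n,\kappa\tau}(\cdot/\ell)$. If all are of the
second type, it carries $P'_{n',\kappa\tau}(\cdot/\ell)$.

Single out a leaf and call its function $B$. The functions on the path from this leaf
to the root are
\begin{equation}
Z_0=B,\qquad Z_j=D_{s_j}(Z_{j-1}\Xi_j),
\label{eq:chain}
\end{equation}
where $\Xi_j$ is the product of the functions at the $p-1$ siblings of $Z_{j-1}$.
The variables $B,\Xi_1,\dots,\Xi_J$ are independent. Write $\Xi=(\Xi_j)_j$ and
\[
R^B(z,\mu)=\E\Big[\frac{Z_J(\mu)}{Z_J(z)}\,\Big|\,B,\Xi\Big].
\]
This is defined for every $B\in\cP$, in particular for the constant function $B=1$.

The zeros of $Z_j$, of $\Xi_j$ and of $Z_{j-1}\Xi_j$ are eigenvalues of matrices to
which \eqref{eq:wegner}--\eqref{eq:shift} apply with $\nu\asymp p^j$. Their exponents
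are $O(p^j)$. Call one of these functions $P$ \emph{regular} if every unit interval
contains at most $np^j$ of its zeros. In that case
\begin{equation}
\sup_{u\in\R}\sum_i\frac1{1+|u-\lambda_i|}\le Cn^2p^j,\qquad
|m_P(z)|\le\frac{Cn^2p^j}{\min(1,\im z)} .
\label{eq:regular}
\end{equation}
For every $D$, the probability that $P$ is not regular is $O(N^{-D})$. Indeed, by the
moment assumption on the seed, all zeros lie in $[-N^{D'},N^{D'}]$ outside an event
of this probability if $D'$ is large. Inside this interval we use \eqref{eq:wegner}
with $r=np^j$ and a union bound. The second bound in \eqref{eq:regular} always holds
with $N$ in place of $n^2$.

Theorem~\ref{thm:comparison} follows from three lemmas. The first is a version of
known determinantal identities, and is proved in the Appendix.

\begin{lemma}
\label{lem:det}
Let $K_j=\E[K_{Z_j}\mid B,\Xi]$. For nonreal $z_a$ and for $\mu_b\ne z_a$,
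\begin{gather}
\E\big[\det[K_{Z_j}(z_a,\mu_b)]_{a,b\le r}\,\big|\,B,\Xi\big]
=\det[K_j(z_a,\mu_b)]_{a,b\le r},\label{eq:det}\\
K_j=\frac1{z-\mu}+e^{s_j(\partial_z^2-\partial_\mu^2)/2}
\Big(\frac{\Xi_j(\mu)}{\Xi_j(z)}K_{j-1}-\frac1{z-\mu}\Big).\label{eq:flow}
\end{gather}
\end{lemma}

In the next two lemmas $z,\mu\in i\R$, with $3\ell\le|z|\le4\ell$ and
$\ell\le|\mu|\le2\ell$. The bounds are uniform in the types of the other leaves. By
conjugation we may assume in the proofs that $z\in\C_+$.

\begin{lemma}
\label{lem:mean}
If $B$ is of the first type and $B'$ is of the second, then
\[
\E\,\big|\E[R^B(z,\mu)-R^{B'}(z,\mu)\mid\Xi]\big|\le Ce^{-c\sqrt n}.
\]
\end{lemma}

\begin{lemma}
\label{lem:memory}
There is $c_*>0$, independent of $\alpha$, such that for $B$ of either type
\[
\E\,|R^B(z,\mu)-R^1(z,\mu)|^2\le Cn^{13}p^{-J}e^{-c_*J}+CN^{-1/4}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
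We have $F(P)\det[(z_a-\mu_b)^{-1}]=\det[K_P(z_a,\mu_b)]$, and the Cauchy determinant
on the left is not zero. By \eqref{eq:det},
\[
\E[F(Z_J(\ell\,\cdot))\mid B,\Xi]=\mathfrak F(\mathbf R^B),\qquad
\mathbf R^B=\big(R^B(\ell z_a,\ell\mu_b)\big)_{a,b\le r},
\]
where $\mathfrak F$ is a polynomial depending only on $F$. All entries of
$\mathbf R^B$ lie in the unit disc, so
\[
\mathfrak F(\mathbf R^B)=\mathfrak F(\mathbf R^1)
+\nabla\mathfrak F(\mathbf R^1)\cdot(\mathbf R^B-\mathbf R^1)
+O(|\mathbf R^B-\mathbf R^1|^2).
\]
The matrix $\mathbf R^1$ is a function of $\Xi$. Hence Lemma~\ref{lem:mean} controls
the change of the linear term when the type of $B$ is switched, and
Lemma~\ref{lem:memory} controls the remainder. Switching all $p^J$ leaves in turn
changes the expectation by at most
\[
Cp^J\big(e^{-c\sqrt n}+N^{-1/4}\big)+Cn^{13}e^{-c_*J}.
\]
It remains to choose $\alpha=15/c_*$.
\end{proof}

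\subsection*{Proof of Lemma~\ref{lem:mean}}

In the variables $z=v+iy/2$, $\mu=v-iy/2$ we have $K_P=\fB_P/(iy)$ and
$(\partial_z^2-\partial_\mu^2)/2=-i\partial_y\partial_v$. So for fixed $P\in\cP$,
equation \eqref{eq:flow} shows that $\Psi^t=y^{-1}\E\fB_{D_tP}$ solves
$\partial_t\Psi^t=-i\partial_y\partial_v\Psi^t$. Let $\vartheta$ be smooth, equal to
$0$ on $(-\infty,-1]$ and to $1$ on $[-1/2,\infty)$. We claim that if $0<d<\im v$ and
$sd<y$, then
\begin{equation}
\Psi^s(y,v)=\frac1{2\pi}\int_{\im w=\im v-d}\int_\R
\vartheta(\xi/d)\,e^{i\xi(v-w)}\,\Psi^0(y+s\xi,w)\,d\xi\,dw .
\label{eq:fourier}
\end{equation}
To see this, replace $\Psi^0(y+s\xi,w)$ on the right by $\Psi^t(y+(s-t)\xi,w)$. Since
the number of zeros is fixed, each derivative of $\Psi^t$ is bounded on the range of
integration. The inner integral therefore decays faster than any power of $|v-w|$.
The derivative in $t$ produces $(-i\partial_w-\xi)\partial_y\Psi^t$, which
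contributes zero after an integration by parts in $w$. At $t=s$ the expression equals
$\Psi^s(y,v)$, because a bounded analytic function on $\C_+$ has Fourier spectrum in
$[0,\infty)$. This proves \eqref{eq:fourier}.

Let $Z_j'$ be the chain \eqref{eq:chain} started from $B'$, and put
\[
\Psi_j=y^{-1}\E[\fB_{Z_j}-\fB_{Z'_j}\mid\Xi],\qquad
\Psi_j^-=\fB_{\Xi_j}\Psi_{j-1}.
\]
By linearity \eqref{eq:fourier} holds with $s_j,\Psi_j,\Psi_j^-$ in place of
$s,\Psi^s,\Psi^0$. Also $|\Psi_j^-|\le|\Psi_{j-1}|\le2/y$.

We need bounds on derivatives for $y\ge\ell/2$ and $\im v\ge\ell/4$. For $P\in\cP$
let $\Gamma=\ell^{-1}+\sup\{|m_P(w)|:\im w\ge\ell/8\}$. If $\zeta\in\C$ and
$|\zeta|\le1/(4\Gamma)$, then \eqref{eq:mono} gives
\[
|\fB_P(y+\zeta,v)|\le
\Big|\frac{P(v+iy/2-i\zeta/2)}{P(v+iy/2+i\zeta/2)}\Big|\le e .
\]
Apply Cauchy's estimate and \eqref{eq:regular} to $Z_{j-1}\Xi_j$ and
$Z'_{j-1}\Xi_j$. For each fixed order $\sigma$ we obtain
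$\E|\partial_y^\sigma\Psi_j^-(y,v)|\le n^C$.

The point $(y_0,v_0)$ corresponding to $(z,\mu)$ satisfies $\ell\le y_0\le6\ell$,
$\re v_0=0$ and $\ell/2\le\im v_0\le3\ell$. Fix an integer $\sigma\ge3$ so large that
$\beta=(\sigma-2)/(\sigma+1)$ satisfies $\alpha\log(1/\beta)\le1/2$. Put
\[
d=\frac{\ell}{4J(1+\kappa\tau)},\qquad Y_0=N^{1/(60\sigma)},\qquad Y_j=Y_{j-1}^\beta .
\]
Then $\log Y_j\ge c\sqrt n$ for all $j\le J$. Let $\eps_j$ be the supremum of
$\E|\Psi_j(y,v)|$ over the set where
\begin{gather*}
\im v=\im v_0-(J-j)d,\qquad|\re v|\le(J-j)Y_0,\\
-(J-j)\kappa\tau d\le y-y_0\le(J-j)\kappa\tau Y_0 .
\end{gather*}
Both $\E\fB_B$ and $\E\fB_{B'}$ are close to $e^{-\pi y}$ by
Lemma~\ref{lem:apriori}(a). Hence $\eps_0\le Y_0^{2-\sigma}$.

Now split the integral \eqref{eq:fourier} for $\Psi_j$ into three parts. The part
where $|\re(v-w)|\le Y_j$ and $\xi\le Y_j$ contributes at most $CY_j^2\eps_{j-1}$ to
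$\eps_j$. The part where $|\re(v-w)|\le Y_j$ and $\xi>Y_j$ contributes at most
$n^CY_je^{-dY_j}$. Where $|\re(v-w)|>Y_j$ we integrate by parts $\sigma$ times in
$\xi$, and get at most $n^CY_j^{1-\sigma}$. Thus $\eps_{j-1}\le Y_{j-1}^{2-\sigma}$
implies
\[
\eps_j\le CY_j^2\,Y_j^{-\sigma-1}+n^CY_j^{1-\sigma}\le Y_j^{2-\sigma}
\]
for large $n$. So $\eps_J\le e^{-c\sqrt n}$, which proves the lemma. \qed

\section{Loss of Memory}
\label{sec:memory}

Let $t_0=0$ and $t_j=s_1+\dots+s_j$. Define operators $T_t$ and $\wT_t$, both equal
to the identity at $t=0$, by
\begin{align*}
T_tf&=e^{-(t-t_{j-1})\partial^2/2}\big(\Xi_j\,T_{t_{j-1}}f\big),\\
\wT_th&=e^{(t-t_{j-1})\partial^2/2}\big(\Xi_j^{-1}\,\wT_{t_{j-1}}h\big),
\qquad t_{j-1}<t\le t_j .
\end{align*}
Write $T=T_{t_J}$ and $\wT=\wT_{t_J}$. By \eqref{eq:flow}, changing the initial
kernel by $f(\mu)h(z)$ changes $K_J$ by $Tf(\mu)\,\wT h(z)$.

The operator $T_t$ preserves $\cP$, since the backward heat flow keeps zeros real.
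(It is a limit of products of operators $1\pm\eps\partial$, which do so by Rolle's
theorem.) The corresponding class for $\wT_t$ is as follows. Let $\cQ$ consist of the
nonzero multiples of the functions $Q(z)=e^{\gamma z}q(z)$ with $\gamma\in\R$, where
\begin{itemize}
\item $q$ is analytic and has no zeros in $\C_+$, and $\im(q'/q)\ge0$;
\item for some integer $M\ge0$, $z^Mq(z)\to1$ as $z\to\infty$ in each half-plane
$\im z\ge y>0$.
\end{itemize}
For $Q\in\cQ$ put $\widetilde m_Q=Q'/Q$. This class is closed under products. It
contains $1/P$ for $P\in\cP$, with $\widetilde m_{1/P}=m_P$, and it contains
$(z-\zeta)^{-1}$ for $\im\zeta\le0$. By Proposition~\ref{prop:class} it is preserved
by $\wT_t$.

\subsection*{An area theorem}

Fix $B,\Xi_1,\dots,\Xi_J\in\cP$ and $L\ge2$, and put
\[
\chi(z)=\frac{L^2}{(z+iL)^2},\qquad \sP_t=T_tB,\qquad\sQ_t=\wT_t(\chi/B),\qquad
\Theta_t=\sP_t\sQ_t .
\]
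The factor $\chi$ is a cutoff which makes the total area finite. The vector field
\[
\fv_t=\tfrac12\big(m_{\sP_t}+\widetilde m_{\sQ_t}\big)
\]
has nonnegative imaginary part. Let the points of $\C_+$ move according to
$\dot z=-\fv_t(z)$, and \emph{kill} a point when it reaches the real axis. The
\emph{mass} of a set of trajectories is the integral of $|\chi|^2$ over their
starting points.

\begin{proposition}
\label{prop:area}
The function $\Theta_t$ is the derivative of a univalent function on $\C_+$, and
\begin{equation}
|\widetilde m_{\sQ_t}(z)-m_{\sP_t}(z)|=|\Theta_t'(z)/\Theta_t(z)|\le3/\im z .
\label{eq:koebe}
\end{equation}
The mass alive at time $t$ has density $|\Theta_t|^2$. For $t\ne t_0,\dots,t_J$,
\begin{equation}
\frac{d}{dt}\int_{\C_+}|\Theta_t|^2\,d^2z=-\int_{\C_+}|\Theta_t'|^2\,d^2z .
\label{eq:area}
\end{equation}
\end{proposition}

\begin{proof}
At the times $t_j$ the factors $\Xi_{j+1}$ and $\Xi_{j+1}^{-1}$ cancel, so $\Theta_t$
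is continuous in $t$. Between these times,
\[
\partial_t\Theta=\tfrac12(\sP\sQ''-\sP''\sQ)=\tfrac12(\sP\sQ'-\sP'\sQ)'=(\fv\Theta)' .
\]
Consequently $\Theta_t(z_t)\,\partial z_t/\partial z_0$ is constant along each
trajectory. Run backward in time, trajectories move upward, and $\fv$ is bounded on
each half-plane $\im z\ge y>0$. So the backward flow from time $t$ to time $0$ is an
injective analytic map $\omega_t:\C_+\to\C_+$, and
\[
\Theta_t=\chi(\omega_t)\,\omega_t'=\Big(\frac{-L^2}{\omega_t+iL}\Big)' .
\]
This proves univalence and identifies the density. Inequality \eqref{eq:koebe} is the
half-plane form of Bieberbach's bound $|a_2|\le2$.

For $t\ne t_j$ the function $\sQ_t$ is a Gaussian convolution along a horizontal
line, hence entire. The exponential factors of $\sP_t$ and $\sQ_t$ cancel. Thus
$\Theta$, $\fv\Theta$ and their derivatives are entire and $O((1+|z|)^{-2})$ on
$\overline{\C}_+$, locally uniformly in $t$. By Green's formula,
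\[
\frac{d}{dt}\int_{\C_+}|\Theta|^2\,d^2z
=2\re\int_{\C_+}\overline\Theta\,(\fv\Theta)'\,d^2z
=-\im\int_\R\overline\Theta\,\fv\Theta\,dx .
\]
Now $\fv\Theta=\frac12\Theta'-\sP'\sQ$, and $\overline\Theta\,\sP'\sQ=\sP\sP'|\sQ|^2$
is real on $\R$. What remains is $-\frac12\im\int_\R\overline\Theta\Theta'\,dx$. By
Green's formula again, this equals the right side of \eqref{eq:area}.
\end{proof}

\subsection*{Decay of the mass near the axis}

Points far from the real axis rarely come back to it, and \eqref{eq:area} removes the
mass which stays close. The next lemma combines these two effects.

\begin{lemma}
\label{lem:decay}
Let $B\in\cP$ be fixed, with $\im m_B(z)\le\Lambda$ for $\im z\ge1$, where
$\Lambda\ge1$. Let the $\Xi_j$ be independent, with
$\|\im m_{\Xi_j}(z)\|_2\le C_0/\ell_j$ for $\im z\ge\ell_j$. Then for $3\le y\le4$,
\[
\E\int_\R|\Theta_{t_J}(x+iy\ell)|^2\,dx\le C\Lambda^2\,\ell^{-1}e^{-c_*J}\,L\log L ,
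\]
where $C$ and $c_*>0$ depend only on $p,\kappa,\tau,C_0$.
\end{lemma}

\begin{proof}
Let $K_1=100\kappa\tau$, and let $K\ge1$ be large in terms of $\kappa,\tau,C_0$. For a
trajectory which is alive and at $z$ at time $t_j$, put
\[
y_j=\im z/\ell_j,\qquad a_j=\ell_j\im m_{\sP_{t_j}}(z),\qquad b_j=K+K_1a_j .
\]
Call it \emph{high} at time $t_j$ if $y_j\ge10K$, and \emph{low} otherwise. Give it
the weight
\[
\varphi_j=\min(b_j,\,b_j^2/y_j)
\]
if it is high, and $\varphi_j=0$ if it is low or has been killed. A high trajectory
has $\varphi_j\ge\min(1,b_j/y_j)\ge1/y_j$. Let $\cE_j$ be the expected integral of
$\varphi_j$ with respect to mass. Let $\mathcal S_j$ be the expected low mass at time
$t_j$, and $\mathcal D_j$ the expected mass killed during $(t_{j-1},t_j]$.

\emph{Step 1: one trajectory.} Write $Y=\im z_t$ and $a=\im m_{\sP_t}(z_t)$. The
backward heat equation gives $\partial_tm_\sP=m_\sP m_\sP'-m_\sP''/2$, so
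\[
\frac d{dt}m_{\sP_t}(z_t)=\tfrac12m_\sP'(m_\sP-\widetilde m_\sQ)-\tfrac12m_\sP'' .
\]
Between the times $t_j$, we therefore have by \eqref{eq:ward} and \eqref{eq:koebe}
\begin{equation}
|\dot a|\le\frac{3a}{Y^2},\qquad \frac a2\le-\dot Y\le a+\frac2Y .
\label{eq:ode}
\end{equation}
Consider the interval $(t_j,t_{j+1}]$, with lengths measured in units of $\ell_{j+1}$
and time in units of $\ell_{j+1}^2$. Its duration lies in $[\tau,\kappa\tau]$, and
\eqref{eq:ode} is unchanged. The initial values are $Y=py_j$ and $a=a_j/p+X$, where
$X=\ell_{j+1}\im m_{\Xi_{j+1}}(z)$. Put
\[
\bar b=K+1.01K_1(a_j/p+X).
\]
As long as $Y\ge10K$, \eqref{eq:ode} shows that $a$ changes by at most a factor
$1.01$, and hence that
\begin{equation}
K+K_1a\le\bar b,\qquad Y\ge py_j-0.01\,\bar b .
\label{eq:during}
\end{equation}

Suppose that the trajectory is high at time $t_j$, and condition on
$\Xi_1,\dots,\Xi_j$. Then $z$ is fixed and $\|X\|_2\le C_0$. Therefore
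$\|\bar b\|_2\le1.01K+0.51K_1a_j$. This is at most $1.01b_j$, and it is at most
$0.56b_j$ if $b_j\ge10K$. By \eqref{eq:during} and the elementary inequality
$\min(1,u/(y-0.01u)_+)\le1.01u/y$,
\[
\varphi_{j+1}\le\min\Big(\bar b,\ \frac{1.01\,\bar b^2}{py_j}\Big).
\]
Use the second entry if $b_j\le y_j$ and the first if $b_j>y_j$. Since $p\ge2$, in
both cases
\begin{equation}
\E[\varphi_{j+1}\mid\Xi_1,\dots,\Xi_j]\le0.6\,\varphi_j .
\label{eq:super}
\end{equation}
Moreover $Y$ stays above $y_j$ during the whole interval unless $0.01\bar b\ge y_j$.
By Markov's inequality,
\begin{equation}
\P\big(Y\text{ reaches }y_j\text{ during }(t_j,t_{j+1}]\,\big|\,\Xi_1,\dots,\Xi_j\big)
\le\min(1,b_j/y_j)\le\varphi_j .
\label{eq:drop}
\end{equation}

Suppose instead that the trajectory is low at time $t_j$ and high at time $t_{j+1}$.
Then $10K\le Y\le10pK$ throughout the interval, and \eqref{eq:ode} forces
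$a_{j+1}\le C$. So $\varphi_{j+1}\le C$.

Put $\mathcal R_j=\sum_{j<i\le J}\mathcal D_i$. By \eqref{eq:super} and
\eqref{eq:drop}, a trajectory which is high at time $t_j$ later ceases to be high with
probability at most $\sum_{i\ge0}0.6^i\varphi_j$. We conclude that
\begin{equation}
\cE_{j+1}\le0.6\,\cE_j+C\mathcal S_j,\qquad\mathcal R_j\le3\cE_j+\mathcal S_j .
\label{eq:rec}
\end{equation}

\emph{Step 2: the low mass.} We claim that for every $\eps>0$ and $j<J$,
\begin{equation}
\mathcal S_j\le\eps\,\cE_j+C_\eps\mathcal D_{j+1}.
\label{eq:low}
\end{equation}
Keep the units of Step 1 and replace $\Theta$ by
$\ell_{j+1}\Theta(\ell_{j+1}\cdot)$. This preserves both the mass and
\eqref{eq:area}. For $t\in(t_j,t_{j+1})$ put
\[
e_t(y)=\int_\R|\Theta_t(x+iy)|^2dx,\qquad I_t=\int_{\C_+}|\Theta_t'|^2d^2z,\qquad
K_2=10pK .
\]
Heights never increase, so $\mathcal S_j\le\mathcal D_{j+1}+\E\int_0^{K_2}e_t(y)\,dy$.
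Integration along vertical segments gives $e_t(y)\le2e_t(y')+2y'I_t$ for $y<y'$.
Average this over $y'\in[K_2,\Gamma K_2]$ with respect to $dy'/(y'\log\Gamma)$. We get
\[
\int_0^{K_2}e_t(y)\,dy\le\frac{2K_2}{\log\Gamma}\int_{K_2}^\infty e_t(y')\frac{dy'}{y'}
+2\Gamma K_2^2I_t .
\]
The integral on the right has expectation at most $2\cE_j+\mathcal S_j$, because by
\eqref{eq:drop} a high trajectory contributes on average at most $1/y_j+\varphi_j$.
By \eqref{eq:area}, $\E\int I_t\,dt\le\mathcal D_{j+1}$. Averaging over $t$ and taking
$\Gamma$ large proves \eqref{eq:low}.

\emph{Step 3: conclusion.} For small $\eps$, \eqref{eq:rec} and \eqref{eq:low} give
\[
\cE_{j+1}\le0.7\,\cE_j+C_1\mathcal D_{j+1},\qquad
\mathcal R_j\le4\cE_j+C_1\mathcal D_{j+1}.
\]
Since $\mathcal R_{j+1}=\mathcal R_j-\mathcal D_{j+1}$, the quantity
$\mathcal U_j=\cE_j+2C_1\mathcal R_j$ satisfies
\[
\mathcal U_{j+1}\le\mathcal U_j-0.3\,\cE_j-C_1\mathcal D_{j+1}\le e^{-c_*}\mathcal U_j
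\]
for some $c_*>0$. Initially, by \eqref{eq:rec},
\[
\mathcal U_0\le C(\cE_0+\mathcal S_0)
\le C\Lambda^2\int_{\C_+}\frac{|\chi|^2\,d^2z}{1+\im z}\le C\Lambda^2L\log L .
\]
So the expected mass in the strip $10K\ell\le\im z\le20K\ell$ at time $t_J$ is at most
$20K\cE_J\le C\Lambda^2e^{-c_*J}L\log L$. By \eqref{eq:koebe},
$|\Theta_{t_J}(x+iy\ell)|$ is comparable to the values of $|\Theta_{t_J}|$ above $x$
in this strip. The lemma follows.
\end{proof}

\subsection*{Proof of Lemma~\ref{lem:memory}}

Take $L=N^{1/8}$. Replacing $(z,\mu)$ by $(z+x,\mu+x)$ amounts to translating $B$ and
all the $\Xi_j$. For $|x|\le L$, \eqref{eq:shift} shows that this changes the
expectation in the lemma by at most $CL(p^J/N)^{1/2}\le CN^{-1/4}$. It therefore
suffices to bound the average over $x\in[-L,L]$. From now on $z$ and $\mu$ denote the
translated points. Since $|R^B|,|R^1|\le1$, we may restrict to the event that $B$ and
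all the $\Xi_j$ are regular.

For $G\in\cP$ put
\[
\theta_G=(z-\mu)\,TG(\mu)\,\wT(1/G)(z).
\]
We pass from $1$ to $B$ by first changing the exponent and then adding the zeros one
at a time. Every intermediate function $G$ obeys \eqref{eq:regular} with $j=0$.

\emph{Step 1: adding one zero.} Let $G_\lambda(w)=(w-\lambda)G(w)$ with
$\lambda\in\R$. Then
\[
K_{G_\lambda}(z,\mu)-K_G(z,\mu)=-\frac{G(\mu)}{(z-\lambda)G(z)} .
\]
Hence $\Delta(\lambda):=R^{G_\lambda}(z,\mu)-R^G(z,\mu)=-\theta_G\,\phi(\lambda)$,
where
\[
\phi(\zeta)=\frac{\wT\big(1/((\cdot-\zeta)G)\big)(z)}{\wT(1/G)(z)}
\]
is analytic for $\im\zeta<\im z$.

A ratio $u=h/Q$ of two solutions of the heat equation satisfies
\begin{equation}
\partial_tu=\tfrac12u''+\widetilde m_Qu',
\label{eq:ratio}
\end{equation}
and it does not change when both are divided by $\Xi_j$. For $\im\zeta<0$ the initial
ratio $(\cdot-\zeta)^{-1}$ has negative imaginary part. So
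Proposition~\ref{prop:max} gives $\im\phi(\zeta)\le0$. By dominated convergence
$-\zeta\phi(\zeta)\to1$ as $\zeta\to-i\infty$. Consequently
$\phi(\zeta)=\int(u-\zeta)^{-1}\nu(du)$ on the lower half-plane, for some probability
measure $\nu$ on $\R$. Put
\[
w(\lambda)=\int\frac{\nu(du)}{1+|u-\lambda|}.
\]

The first step of the chain adds to $\lambda$ an independent Gaussian diagonal entry
of variance $s_1=\tau p^{-2}$. Thus $\Delta$ is the convolution of this Gaussian with
a function bounded by $2$. It is entire, and $|\Delta(\zeta)|\le C$ for
$|\im\zeta|\le1$. Consider the rectangle $|\re\zeta-\lambda|\le1$,
$-1/n\le\im\zeta\le1$. On its lower side $|\Delta|\le Cn|\theta_G|w(\lambda)$, and
this side has harmonic measure at least $1-C/n$ as seen from $\lambda$. By the
two-constants theorem and $N\le p^n$,
\[
|\Delta(\lambda)|\le C\min\big(1,n|\theta_G|w(\lambda)\big)^{1-C/n}
\le Cn|\theta_G|w(\lambda)+CN^{-10}.
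\]
Summing over the zeros of $B$ and using \eqref{eq:regular}, we obtain
\begin{equation}
\sum_{\lambda:\,B(\lambda)=0}|R^{G_\lambda}(z,\mu)-R^G(z,\mu)|
\le Cn^3|\theta_G|+CN^{-9}.
\label{eq:addone}
\end{equation}

\emph{Step 2: from $1$ to $B$.} For $G(w)=e^{-\gamma w}$ we have
$\partial_\gamma K_G=G(\mu)/G(z)$, so $\partial_\gamma R^G=\theta_G$. Having reached
the exponent of $B$, add its $M\le pN$ zeros in uniformly random order. When $i$ zeros
are present, the next increment has conditional mean modulus at most $(M-i)^{-1}$
times the right side of \eqref{eq:addone}. Since $\sum_{i<M}(M-i)^{-1}\le Cn$,
\begin{equation}
|R^B(z,\mu)-R^1(z,\mu)|\le Cn^4\int|\theta_G|\,\pi_B(dG)+CN^{-8}.
\label{eq:telescope}
\end{equation}
Here $\pi_B$ is a probability measure on the intermediate functions. It depends on
$B$, but not on $\Xi$ or $x$.

\emph{Step 3: inserting the cutoff.} Let $Q_t=\wT_t(1/G)$. Between the times $t_j$,
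the function $\widetilde m_{Q_t}$ itself solves \eqref{eq:ratio}. Apply
Proposition~\ref{prop:max} to it after subtracting its constant value at infinity. At
time $t_j$ it changes by $m_{\Xi_{j+1}}$. With \eqref{eq:regular} this gives
$|\widetilde m_{Q_t}|\le Cn^2p^{2J}$ on the half-plane $\{\im w\ge\ell\}$.

The function $\wT_t(\chi/G)/Q_t-\chi$ vanishes at $t=0$ and solves \eqref{eq:ratio}
up to the term $\frac12\chi''+\widetilde m_{Q_t}\chi'$. By
Proposition~\ref{prop:max} it is $O(n^2p^{2J}/L)=o(1)$ on the same half-plane. Since
$|\chi(z)|\ge1/3$, it follows that $|\wT(1/G)(z)|\le4|\wT(\chi/G)(z)|$. Also
$|TG(\mu)|\le|TG(z)|$ by \eqref{eq:mono}. Hence
\[
|\theta_G|\le24\,\ell\,|\Theta_{t_J}(z)|,
\]
where $\Theta$ is built from $G$ in place of $B$.

Now condition on $B$, square \eqref{eq:telescope}, and use Jensen's inequality.
Lemma~\ref{lem:decay} applies to each $G$, with $\Lambda=Cn^2$ and with $C_0$ given by
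\eqref{eq:moments}. The average over $x\in[-L,L]$ of $\E|R^B-R^1|^2$ is thus at most
\[
Cn^8\cdot\ell^2\cdot n^4\,\ell^{-1}e^{-c_*J}\log L+CN^{-1}
\le Cn^{13}p^{-J}e^{-c_*J}+CN^{-1}.
\]
This completes the proof. \qed

\section{The Limit Process}
\label{sec:limit}

We prove parts (b) and (c) of Theorem~\ref{thm:main}. Let
$t\in\{0,\tau,\kappa\tau\}$. The proof of part (a), used also with $\kappa=1$, shows
that $\delta_{n,t}$ converges in law to a stationary random analytic function
$\delta_t$. By Lemma~\ref{lem:apriori}(b) all moments converge, locally uniformly for
$\im z\ge1$, and $\E\delta_t=\E\delta_t^2=0$. Put
\[
W_t(y)=\E|\delta_t(iy)|^2=2\Var\im\delta_t(iy),\qquad y\ge1 .
\]
The variance in part (b) is $y^2W_{\kappa\tau}(y)/2$. The function
$\E|\delta_t(z)|^2$ is subharmonic, bounded and independent of $\re z$. So $W_t$ is
convex and nonincreasing. By \eqref{eq:rg}, $\delta_0(z)$ is the average of $p$
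independent copies of $\delta_\tau(z/p)$, whence for $y\ge p$
\begin{equation}
W_0(y)=W_\tau(y/p)/p .
\label{eq:superpose}
\end{equation}
Below $y$ is large, and estimates at level $n$ are meant in the limit $n\to\infty$
with $y$ fixed.

By \eqref{eq:step} and Lemma~\ref{lem:apriori}(b), for all $s\le\kappa\tau$ we have
$\|\delta_{n,s}(z)-\delta_{n,0}(z)\|_4\le C/\im z$. Iterate this over $j$ levels, and
use the fourth moment bound for a sum of independent centered variables. The function
$h(y)=\|\delta_\tau(iy)\|_4$ then satisfies
\[
h(y)\le Cp^{-j/2}h(y/p^j)+C_j/y,\qquad y\ge p^j,
\]
with $C$ independent of $j$. Fix $j$ with $Cp^{-j/2}\le p^{-2j/5}$. Iteration gives
$h(y)\le Cy^{-2/5}$, and the same bound follows for every $\delta_{n,s}$. By Cauchy's
estimate, at $z=iy$,
\[
\|\delta_{n,s}\delta'_{n,s}\|_2\le Cy^{-9/5},\qquad
\|\delta'_{n,s}-\delta'_{n,0}\|_2\le Cy^{-2},\qquad
\|\delta''_{n,0}\|_2\le Cy^{-2}.
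\]
Insert these bounds into \eqref{eq:ito}. Up to an error $O(y^{-9/5})$ in $L^2$, we
find $\delta_{n,t}(iy)=\delta_{n,0}(iy+i\pi t)+\mathcal N_t(iy)$. The two terms are
orthogonal, and $\E|\mathcal N_t(iy)|^2\to\pi t/(2y^3)$ by \eqref{eq:qv}. Therefore
\begin{equation}
W_t(y)^{1/2}=\Big(W_0(y+\pi t)+\frac{\pi t}{2y^3}\Big)^{1/2}+O(y^{-9/5}).
\label{eq:variance}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Put $u(y)=(yW_\tau(y))^{1/2}$. Cauchy's estimate gives
\begin{equation}
|W_0(y+\pi\tau)^{1/2}-W_0(y)^{1/2}|\le Cy^{-1}W_0(y/2)^{1/2}.
\label{eq:cauchy}
\end{equation}
The right side is $O(y^{-7/5})$. So \eqref{eq:superpose} and \eqref{eq:variance}
imply $|u(y)-u(y/p)|\le Cy^{-9/10}$. Hence $u$ is bounded, the limit
$u_\infty(y)=\lim_ju(p^jy)$ exists, and $|u(y)-u_\infty(y)|\le Cy^{-9/10}$.

Since $W_\tau$ is monotone and $u_\infty(py)=u_\infty(y)$, all values of $u_\infty$
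are comparable. Suppose that they are zero. Then $W_\tau(y)^{1/2}\le Cy^{-7/5}$, and
\eqref{eq:variance} and \eqref{eq:cauchy} give
\[
W_\tau(y)=W_0(y)+\frac{\pi\tau}{2y^3}+O(y^{-16/5}).
\]
Thus $u(y)>u(y/p)$ for all large $y$, which is impossible when $u\to0$. We conclude
that $W_\tau(y)\asymp1/y$. By \eqref{eq:superpose} and \eqref{eq:variance} the same
holds for $W_0$ and $W_{\kappa\tau}$ at large $y$. Monotonicity and boundedness extend
it to all $y\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Now \eqref{eq:variance} reads $W_t(y)=W_0(y+\pi t)+o(y^{-2})$. Combine the cases
$t=\tau$ and $t=\kappa\tau$ with \eqref{eq:superpose}. The function $W=W_{\kappa\tau}$
then satisfies
\begin{equation}
W(y)=\frac1p\,W\Big(\frac{y+b}p\Big)+o(y^{-2}),\qquad
b=\pi\tau\big(p-(p-1)\kappa\big)>0 .
\label{eq:fingerprint}
\end{equation}
As $W$ is convex and comparable to $1/y$, we have $-W'(y)\ge cy^{-2}$. Hence at most
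one number $b$ satisfies \eqref{eq:fingerprint}. The law of $\Lambda_\tau$ determines
$W$, so it determines $\tau$. For the Poisson process of intensity one,
$W(y)=\pi/y$, which satisfies the relation with $b=0$.
\end{proof}

\section{Appendix}
\label{sec:appendix}

We collect the facts about the heat flow which were used above. Exponential factors
only cause translations, because
\begin{equation}
e^{\pm s\partial^2/2}\big(e^{\pm\gamma z}f\big)(z)
=e^{\pm(\gamma z+s\gamma^2/2)}\,\big(e^{\pm s\partial^2/2}f\big)(z+s\gamma).
\label{eq:galilei}
\end{equation}

\begin{proposition}
\label{prop:class}
If $Q\in\cQ$, then $Q_t=e^{t\partial^2/2}Q\in\cQ$. The limit at infinity in the
definition of $\cQ$ is uniform for bounded $t$.
\end{proposition}

\begin{proof}
By \eqref{eq:galilei} we may take $Q=q$. The limit $z^Mq_t(z)\to1$ follows by
dominated convergence. Along a horizontal line in $\C_+$, the argument of $q$ increases
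from $-M\pi$ to $0$. If $M=0$, then $q$ is constant. Otherwise, for
$\psi\notin\pi\Z$, the function $\im(e^{-i\psi}q)$ has exactly $M$ sign changes on the
line. Convolution with a Gaussian does not increase the number of sign changes of a
bounded continuous function \cite{Karlin}. So $\im(e^{-i\psi}q_t)$ has at most $M$.

Choose a line containing no zero of $q_t$. This excludes at most countably many lines.
If there are $k$ zeros above it, the argument of $q_t$ increases along it by
$(M+2k)\pi$. This produces at least $M+2k$ sign changes, so $k=0$. If the argument
decreased somewhere, there would be at least $M+2$ sign changes for a suitable $\psi$.
Hence $\im(q_t'/q_t)\ge0$.
\end{proof}

\begin{proposition}
\label{prop:max}
Let $Q_t$ be as above for $0\le t\le s$, and let $\Omega=\{\im z\ge y\}$ with $y>0$.
Let $u_t$ be analytic in $\C_+$ and continuously differentiable in $t$. Suppose that
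$u_t\to0$ at infinity in $\Omega$, uniformly in $t$, and that
$|\partial_tu-\frac12u''-\widetilde m_{Q_t}u'|\le b$ on $\Omega$. Then for every real
$\psi$,
\[
\sup_\Omega\im(e^{i\psi}u_s)\le\sup_\Omega\im(e^{i\psi}u_0)+bs .
\]
In particular $\sup_\Omega|u_s|\le\sup_\Omega|u_0|+bs$.
\end{proposition}

\begin{proof}
We may take $\psi=0$. If the claim fails, then for some $b'>b$ the function
$\im u_t(z)-b't$ attains its maximum over $[0,s]\times\Omega$ at a time $t>0$. Since it
is harmonic in $z$, we may take the maximum point on $\partial\Omega$. At this point
$\im u'=0$, $\re u'\le0$ and $\im u''\le0$. As $\im\widetilde m_{Q_t}\ge0$, we get
$\partial_t\im u\le b<b'$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
Consider one step $D_s$ applied to a fixed $P$. Put
$\widetilde K_P=K_P-(z-\mu)^{-1}$, which is entire in $\mu$, and
$\widetilde K^s_P=e^{s(\partial_z^2-\partial_\mu^2)/2}\widetilde K_P$. We claim that
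for every $r$ and every constant $r\times r$ matrix $(c_{ab})$,
\begin{equation}
\E\det\big[c_{ab}+\widetilde K_{D_sP}(z_a,\mu_b)\big]
=\det\big[c_{ab}+\widetilde K_P^s(z_a,\mu_b)\big].
\label{eq:onestep}
\end{equation}
Entire functions of $z-\mu$ of exponential type are invariant under
$e^{s(\partial_z^2-\partial_\mu^2)/2}$. With \eqref{eq:galilei}, this reduces the
claim to exponent zero. By continuity we may assume that the zeros
$\lambda_1,\dots,\lambda_M$ are distinct.

Let $\Delta$ be the Vandermonde determinant and $G_s$ the centered Gaussian density of
variance $s$. The ordered eigenvalues $x_i$ of $\diag(\lambda_i)+\sqrt s\,\Phi$ have
density $\Delta(x)\det[G_s(x_i-\lambda_j)]/\Delta(\lambda)$; see \cite{Johansson}. Let
$I_\lambda$ denote Lagrange interpolation at the points $\lambda_i$. Let $\mathcal A$
be a linear map from the space of polynomials of degree less than $M$ to continuous
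functions of polynomial growth. On that space,
$\det(I_x\mathcal A)=\det[(\mathcal Aw^{j-1})(x_i)]/\Delta(x)$. Andr\'eief's identity
therefore gives
\[
\E\det(I_x\mathcal A)=\det\big(I_\lambda e^{s\partial^2/2}\mathcal A\big)
=\det\big(I_\lambda e^{s\partial^2/2}\mathcal Ae^{-s\partial^2/2}\big).
\]
The last equality holds because $e^{-s\partial^2/2}$ has determinant one on this space.

Take $\mathcal Af=f+\sum_{a,b}t_{ab}f(\mu_b)(\cdot-z_a)^{-1}$. Comparing residues in
$z$ shows that $(I_\lambda(\cdot-z)^{-1})(\mu)=\widetilde K_P(z,\mu)$. The last display
thus becomes the identity of $r\times r$ determinants
\[
\E\det\big(1+t\,\widetilde K_{D_sP}^{\,\mathsf T}\big)
=\det\big(1+t\,(\widetilde K_P^s)^{\mathsf T}\big).
\]
Compare coefficients in the $t_{ab}$. The expectation of each minor of
$\widetilde K_{D_sP}$ equals the same minor of $\widetilde K^s_P$, and
\eqref{eq:onestep} follows.

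The case $r=1$ gives \eqref{eq:flow}. We prove \eqref{eq:det}, for all $r$, by
induction on $j$. It says that expectation commutes with taking minors. This property
is preserved when rows and columns are multiplied by the fixed numbers
$\Xi_j(z_a)^{-1}$ and $\Xi_j(\mu_b)$, and when a constant matrix is added. It is also
preserved by the heat operators, since each $z_a$ and each $\mu_b$ occurs in exactly
one factor of each term of a minor. Fubini's theorem applies because, given $B$ and
$\Xi$, the zeros have moments of all orders. An application of \eqref{eq:onestep},
conditionally on $Z_{j-1}$, completes the induction.
\end{proof}

\end{document}
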